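\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[left=2.5cm,right=2.5cm,top=3cm,bottom=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\B}{\mathbb B}
\newcommand{\G}{\mathscr G}
\newcommand{\kk}{\mathsf k}
\newcommand{\Rs}{{}^*\R}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\allowdisplaybreaks

\begin{document}

\title[The Yang--Mills energy spectrum]{Discreteness of the Yang--Mills energy spectrum in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Yang--Mills connections of bounded energy on a closed real-analytic Riemannian four-manifold, for an arbitrary compact structure group. We prove that they fall into finitely many classes under bundle isomorphisms and deformations through Yang--Mills connections. In particular, the critical values of the Yang--Mills functional have no finite accumulation point. No assumption is made on the number, the nondegeneracy or the self-duality of the bubbles. We first reduce the equation near a tree of weakly interacting bubbles to finitely many variables. Next we describe how the reduced equations depend on the interactions, up to doubly exponentially small errors. Finally we prove a finiteness theorem for the zeros of functions of this kind.
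\end{abstract}

\maketitle

\section{Introduction and Main results}

\subsection{The Yang--Mills functional}
Let $(M,g)$ be a closed Riemannian four-manifold and $G$ a compact Lie group, with an invariant inner product on its Lie algebra. The energy of a connection $A$ on a principal $G$-bundle over $M$ is
\[
\mathcal{YM}(A)=\frac12\int_M|F_A|^2,
\]
and its Euler--Lagrange equation is
\begin{equation}\label{YM}
d_A^*F_A=0.
\end{equation}
Instantons minimize the energy. There are many other solutions, already for $SU(2)$ over the round sphere \cite{SSU,SS}, and they have not been classified. A basic question is whether their energies can accumulate at a finite value.

Near a fixed solution they cannot, because \eqref{YM} is analytic and elliptic modulo gauge; compare \cite{Simon}. However, a sequence of solutions with bounded energy converges only to a tree of bubbles \cite{U1,U2,Taubes}, and the question has been understood only at low energy. Gaps above the minimal energy were obtained under curvature or genericity assumptions in \cite{BL,Fe16,GKS}. Obstructions to the formation of a single bubble are studied in \cite{Ga}. Recently, Waldron and Yin \cite{WY} analysed instanton--anti-instanton configurations. They deduced that on the trivial $SU(2)$-bundle over $S^4$ the critical values below the energy of four instantons form a discrete set. Discreteness at all levels for analytic metrics was announced in Feehan's preprint \cite{Fe15}. To our knowledge that proof has not been completed, and we do not use it.

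\subsection{Critical points near weakly interacting bubbles}
For the critical Sobolev equation, the decomposition of Struwe \cite{St} was made quantitative by Figalli and Glaudo \cite{FG} and by Deng, Sun and Wei \cite{DSW}. A version of this method was given by Piccione, Yang and Zhao \cite{PYZ} for a nonlocal Sobolev inequality. They decompose an almost critical point into weakly interacting bubbles. By localizing near each bubble, they show that the spectral gap of the individual bubbles survives for the sum, uniformly as the interactions tend to zero \cite[Proposition 4.2]{PYZ}. The problem is then decided by finitely many quantities, namely the coefficients of the bubbles and their interactions. These are estimated by testing the equation against the low modes \cite[Proposition 4.3]{PYZ}.

We likewise reduce \eqref{YM} to finitely many quantities. Two adjacent bubbles are joined by a cylinder of length $T$, and $e^{-T}$ measures their interaction. The interactions behave differently here. In \cite{PYZ} the bubbles are positive and nondegenerate, so the leading interaction cannot cancel. Yang--Mills bubbles may be degenerate, and their interactions may cancel to any order. Moreover, the decay rates on the cylinder are integers. The resulting resonances produce series in $e^{-T}$ and $T$, which one cannot expect to converge.

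The same difficulty is familiar from Dulac's problem on limit cycles. There it is overcome by quasianalyticity, following Ilyashenko \cite{Il}; see \cite{Mo} for families and \cite{KRS} for an o-minimality theorem in the nonresonant case. We prove the resonant statement in several variables that we need (Proposition \ref{finite}). Its proof borrows \L ojasiewicz's use of Weierstrass preparation \cite{Lo,DvdD} and valuation-theoretic ideas from \cite{DMM,Wi}. Our description of the necks is inspired by the characterization of Gevrey expansions through exponentially small differences \cite{RS}, and by optimal truncation \cite{Ne}.

\subsection{Yang--Mills connections of bounded energy}
\begin{definition}
Two Yang--Mills connections on principal $G$-bundles over $M$ are \emph{equivalent} if, after a bundle isomorphism covering the identity, they are joined by a smooth path of Yang--Mills connections.
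\end{definition}

The main theorem reads as follows.

\begin{theorem}\label{main}
Let $(M,g)$ be a closed real-analytic Riemannian four-manifold, let $G$ be a compact Lie group, and let $E<\infty$. Then the Yang--Mills connections with $\mathcal{YM}(A)\le E$, on all principal $G$-bundles over $M$, form finitely many equivalence classes.
\end{theorem}

\begin{corollary}\label{cor}
Under the same assumptions, $\mathcal{YM}$ has only finitely many critical values in $[0,E]$. In particular, for every $c\ge0$ there is $\varepsilon>0$ such that no Yang--Mills connection satisfies $0<|\mathcal{YM}(A)-c|<\varepsilon$.
\end{corollary}

These results cover the round $S^4$, flat tori and $\mathbb{CP}^2$ with the Fubini--Study metric, at all energies and for all groups. The proof is not effective, and it uses the analyticity of $g$ near the points of concentration.

From Yang--Mills theory we need only the following results of Uhlenbeck \cite{U1,U2}; see also \cite[Sections 2.3 and 4.4]{DK}.

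\begin{proposition}\label{Uh}
\textup{(1)} There are $r_0,\varepsilon_0,C>0$ such that a Yang--Mills connection on $B(x,r)\subset M$, $r\le r_0$, with $\|F_A\|_{L^2}\le\varepsilon_0$ satisfies $|F_A(x)|\le Cr^{-2}\|F_A\|_{L^2}$.

\textup{(2)} Let $A_n$ be Yang--Mills for smoothly convergent metrics, with uniformly bounded curvature on a neighbourhood of a compact domain. Then a subsequence converges smoothly on this domain after bundle isomorphisms.

\textup{(3)} Let $I'\Subset I$ be bounded intervals, and let $A$ be Yang--Mills on $I\times S^3$ for a metric in a $C^\infty$-compact family. If $\sup|F_A|$ is small enough, then $\|A\|_{C^j}\le C_j\sup|F_A|$ for all $j$ in some trivialization over $I'\times S^3$.
\end{proposition}

Section \ref{s2} introduces a class of functions of the neck lengths. Section \ref{s3} treats the equation on one neck. In Section \ref{s4} we give the profile decomposition and deduce Theorem \ref{main} and Corollary \ref{cor} from two propositions, which are proved in Section \ref{s5}.

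\textbf{Notations.} The letters $c,C$ denote positive constants that may change from line to line. When we speak of holomorphic maps, real Banach spaces are complexified, and the maps are real at real points. For tuples of parameters, $|\cdot|$ is the maximum norm.

\section{Functions of the neck lengths}\label{s2}
Given $C\ge2$, put
\[
\Sigma=\{T\in\C:|T|>C,\ |\arg T|<1/C\},\qquad \Delta_0=\{(e^{-T},T):T\in\Sigma\},
\]
and for integers $K\ge C$ put
\[
\Delta_K=\{(\lambda,S)\in\C^2:|\lambda|<K^{-C},\ |S|<K\}.
\]
We regard $\Delta_0$ as a complex curve. On $\Delta_K$ the quantities $e^{-T}$ and $T$ have become independent variables.

\begin{definition}\label{class}
Let $\B$ be a ball with real centre in a Banach space. A Banach-valued map $\Phi(x,T_1,\dots,T_m)$ belongs to the class $\G$ if, for some $C$, there are holomorphic maps $\Phi_{\mathbf K}$ on $\B\times\Delta_{K_1}\times\dots\times\Delta_{K_m}$, where each $K_i$ is $0$ or an integer $\ge C$, with the following properties. They are bounded by $C$, the map $\Phi_{\mathbf 0}$ is $\Phi$, and
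\begin{equation}\label{cons}
\|\Phi_{\mathbf K}-\Phi_{\mathbf K'}\|\le Ce^{-K_i/C}
\end{equation}
on the common domain whenever $\mathbf K'$ arises from $\mathbf K$ by replacing one nonzero entry $K_i$ by $K_i+1$ or by $0$.
\end{definition}

We call the $\Phi_{\mathbf K}$ the \emph{models} of $\Phi$. We may always shrink $\B$ and increase $C$. Analytic functions of $x$ and the functions $e^{-T_i}$ belong to $\G$.

\begin{proposition}\label{coef}
Let $\Phi\in\G$.
\begin{enumerate}
\item The partial derivatives of $\Phi$ belong to $\G$.
\item Split $\{1,\dots,m\}=I\sqcup J$, and let $\Phi^K$ be the model with $K_i=K$ on $I$ and $K_j=0$ on $J$. As $K\to\infty$, the coefficient of $\lambda_I^\beta$ in $\Phi^K$ converges locally uniformly to a polynomial $c_\beta$ in $S_I$. Its coefficients are holomorphic in $(x,T_J)\in\B\times\Sigma^J$ and belong to $\G$.
\item If $m=1$, there is a holomorphic map $\Phi_\infty(x)$ to which all the models are as close as we wish, uniformly, once $C$ has been increased enough.
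\end{enumerate}
\end{proposition}

\begin{proof}
(1) Use Cauchy's estimates. For $\partial_{T_i}\Phi$, apply the vector field $\partial_{S_i}-\lambda_i\partial_{\lambda_i}$, which is tangent to $\Delta_0$, to the model with $2K_i$ in place of $K_i$.

(2) Fix any values of $K_j$, $j\in J$, zero or not. For $|S_I|<K$ the coefficient of $\lambda_I^\beta$ is bounded by $CK^{C|\beta|}$. It changes by at most $mC(K+1)^{C|\beta|}e^{-K/C}$ when $K$ increases by one. Hence the limit exists, is entire in $S_I$, and is $O((1+|S_I|)^{C|\beta|})$. It is therefore a polynomial, with coefficients bounded uniformly in $K_J$. To obtain \eqref{cons} for these coefficients and an index $j\in J$, compare each of the two limits with the term $K=K_j$ of its sequence.

(3) The polynomial $c_0$ is bounded, so it is a function $\Phi_\infty(x)$. For $|\lambda|<K^{-C-1}$, Schwarz's lemma and \eqref{cons} give $\Phi_K-\Phi_\infty=O(1/K)$. For $\Phi$ itself, take $K=\lceil2|T|\rceil$.
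\end{proof}

For one neck it is enough to approximate on the real axis.

\begin{proposition}\label{crit}
Let $\Phi$ be bounded and holomorphic on $\B\times\Sigma$. Suppose that for all large $K$ there is a holomorphic map $\Psi_K$ on $\B\times\Delta_K$ such that $\|\Psi_K\|\le C$ and
\[
\|\Phi(x,T)-\Psi_K(x,e^{-T},T)\|\le Ce^{-K/C}\qquad\text{for }x\in\B\text{ and real }T\in(C\log K,K).
\]
Then $\Phi\in\G$.
\end{proposition}

\begin{proof}
We take $\Phi_K=\Psi_{K^4}$ and a much larger constant $C'$, and we omit $x$ from the notation.

Let $(e^{-T},T)\in\Delta_0\cap\Delta_K$, these sets being defined with $C'$. On the disc with centre $\operatorname{Re}T$ and radius $\operatorname{Re}T/(2C)$, the difference between $\Phi$ and $\Phi_K$ is bounded and holomorphic. It is $O(e^{-cK^4})$ on the real diameter. The point $T$ lies in the concentric disc of half the radius, so the two-constants theorem gives \eqref{cons} for $K'=0$.

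Next let $\Psi=\Phi_{K+1}-\Phi_K$ and $T_0=4C\log(K+1)$. The function $\Psi(e^{-T},T)$ is bounded on the half-disc $\operatorname{Re}T>T_0$, $|T-T_0|<K^4/2$, and is $O(e^{-cK^4})$ on its real radius. In either quarter-disc, the harmonic measure of this radius at $T_0+z$ is at least
\[
1-\tfrac2\pi|\arg z|-2K^{-4}\operatorname{Re}z .
\]
This is at least $c/K$ if $\operatorname{Re}z=1$ and $|z|\le8K$. Fix $\lambda$ with $|\lambda|=e^{-T_0-1}$. It follows that $\Psi(\lambda,S)=O(e^{-cK^3})$ at the $K$ points $S=-\log\lambda+2\pi in$, $0\le n<K$.

The Lagrange polynomials of these nodes are bounded by $C_1^K$ for $|S|\le K$. By Hermite's formula on the circle $|S|=K^4/2$, the interpolation error there is $O((C_1K^{-3})^K)$. Thus $\Psi(\lambda,S)=O(e^{-K})$ for $|S|\le K$. The maximum principle extends this to smaller $|\lambda|$.
\end{proof}

\section{Spectrum of the linear operator on a neck}\label{s3}
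On the annulus $e^{-T}\le|y|\le1$ in $\R^4$ we consider metrics $\delta+\kappa(y)$, where $\kappa(0)=0$ and $\kappa$ is bounded and holomorphic on a polydisc of radius $R_0$. Here $R_0\ge100$ is a large absolute constant, and $\|\kappa\|$ is the supremum norm. Let $d_0^*$ be the Euclidean codifferential. We study the elliptic system
\begin{equation}\label{fixed}
d_A^*F_A+dd_0^*A=0,\qquad A=\textstyle\sum_jA_j\,dy^j .
\end{equation}
Write $y=e^{-t}\omega$ with $\omega\in S^3$, and put $v=e^{-t}(A_1,\dots,A_4)$ and $D=(1-\Delta_{S^3})^{1/2}$. Then $D=k$ on spherical harmonics of degree $k-1$, so the spectrum of $D$ is $\{1,2,\dots\}$. Equation \eqref{fixed} becomes
\begin{equation}\label{cyl}
-\ddot v+D^2v=\mathcal N(v)\qquad\text{on }[0,T]\times S^3.
\end{equation}
The right side is a sum of products of $e^{-t}$, the coordinates $\omega_j$, and derivatives of $v$ of order at most two along $\partial_t$ and the rotation fields. The coefficients are convergent power series in $y$, holomorphic in $\kappa$. We shall use the following structure.
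\begin{itemize}
\item[(N)] Each term contains either at least two factors involving $v$, or one such factor and a factor $e^{-t}$. Terms of the second kind have coefficients $O(\|\kappa\|)$.
\end{itemize}

Let $f_k$ be the component of $f$ with $D=k$. Let $\mathcal X$ be the space of functions on $S^3$ with the norm $\sum_kk^2\|f_k\|_{L^2}$. On the cylinder we use
\begin{equation}\label{norm}
\|f\|=\sum_kk^2\sup_t\|f_k(t)\|_{L^2}.
\end{equation}
For $k\le l$, the product $f_kh_l$ has components only for $|j-l|<k$. Since $\|f_k\|_\infty\le Ck\|f_k\|_{L^2}$, we get
\begin{equation}\label{alg}
\sum_jj^2\|(f_kh_l)_j\|_{L^2}\le Ck^2l^2\|f_k\|_{L^2}\|h_l\|_{L^2}.
\end{equation}
Thus multiplication is bounded in both norms.

Given $b^\pm\in\mathcal X$ and $f$, define $p^\pm$ by
\begin{equation}\label{ppm}
\pm\dot p^\pm+Dp^\pm=Df,\qquad p^+(0)=b^+,\quad p^-(T)=b^-,
\end{equation}
and put $v=\frac12D^{-2}(p^++p^-)$. Then
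\begin{equation}\label{jet}
p^\pm=D^2v\mp D\dot v,\qquad \ddot v=D^2v-f .
\end{equation}
So every derivative of $v$ of order at most two is a bounded linear function of $(p^+,p^-,f)$ which preserves the modes. In this way \eqref{cyl} becomes a fixed point equation $f=\mathcal N(f;b^\pm,\kappa)$.

\begin{proposition}\label{small}
There are $\varepsilon_1,\varepsilon_2>0$, independent of $T>6$, with the following properties. If $\|b^\pm\|_{\mathcal X},\|\kappa\|<\varepsilon_1$, the fixed point equation has exactly one solution with $\|f\|\le\varepsilon_2$. If $\|\kappa\|<\varepsilon_1$, every solution of \eqref{cyl} that is small enough in $C^7$, independently of $T$, arises in this way, with
\begin{equation}\label{data}
b^+=(D^2v-D\dot v)(0),\qquad b^-=(D^2v+D\dot v)(T).
\end{equation}
The map
\[
V(b^\pm,\kappa,T)=\big(v(t),v(T-t)\big)_{1\le t\le2}
\]
extends holomorphically to $T$ in a sector $\Sigma$, and it is bounded in every $H^N([1,2]\times S^3)$.
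\end{propos
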